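# Transport noise mixes two-dimensional Euler flows and forces exponential gradient growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of the 2D Euler equation with smooth transport noise, for a class of noises on the torus and the sphere. The class contains every isotropic noise on the sphere other than rigid rotations, and the amplitude may be arbitrarily small. For every bounded initial vorticity, the velocity tends to zero almost surely. For every nonzero datum in $W^{2,2}$, the vorticity gradient almost surely grows at least exponentially, at an explicit rate independent of the datum. The perimeter of a vortex patch does too. These are stochastic versions, for all data and with rates, of the conjectures of Šverák and Yudovich.

## 1. Results

Let $S$ be the torus $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ or the unit sphere $\mathbb S^2$, with normalized area measure. Put $G=(-\Delta)^{-1}$ on mean-zero functions, and $G1=0$. We study

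$$d\omega+u\cdot\nabla\omega\,dt+\sum_j\xi_j\cdot\nabla\omega\circ dW^j=0,\qquad u=\nabla^\perp G\omega. \tag{1}$$

A *noise* is a finite or infinite family of divergence-free fields with $\sum_j\|\xi_j\|_{C^m}^2<\infty$ for every $m$.

Lang and Crisan [LC] proved on $\mathbb T^2$ that (1) is globally well posed and preserves $W^{k,2}$ regularity for $k\ge2$. Bounded vorticity was treated in [BFM]. The solution is $\omega_t=\omega_0\circ X_t^{-1}$ for an area-preserving flow $X_t$, so all $L^p$ norms are conserved. We ask what happens as $t\to\infty$.

Write
$$L_j=\xi_j\cdot\nabla,\qquad \mathcal LB=\tfrac12\sum_j[L_j,[L_j,B]].$$
Operator inequalities refer to quadratic forms on mean-zero functions. Call the noise **admissible** if:

- **(A1)** $\mathcal LG\le0$. That is, the noise does not inject kinetic energy on average.
- **(A2)** $\lambda:=\min_e\sum_j\langle\nabla_e\xi_j,e\rangle^2>0$, the minimum being over all unit tangent vectors.
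- **(A3)** No nonconstant eigenfunction $f$ of $\Delta$ has all $L_jf$ in the eigenspace of $f$.

If $(\xi_j)$ is admissible, so is $(\kappa\xi_j)$ for every $\kappa>0$.

**Theorem 1.** *Let the noise be admissible, and let $\omega_0$ have mean zero and $\|\omega_0\|_\infty\le M$.*

**(a) Damping and mixing.** *There are $\alpha,C>0$, depending only on the noise and $M$, such that*
$$\mathbb E\|u_t\|_\infty\le Ct^{-\alpha},\qquad \|u_t\|_\infty=O(t^{-\alpha})\quad\text{a.s.}$$
*Moreover, $\mathbb E\|f\circ X_t^{-1}\|_{H^{-1/2}}^2\le Ct^{-\alpha}\|f\|_2^2$ for every mean-zero $f\in L^2$.*

**(b) Exponential growth.** *For every Jordan curve $\Gamma$ of zero area,*
$$\liminf_{t\to\infty}\tfrac1t\log\operatorname{length}(X_t\Gamma)\ge\lambda\quad\text{a.s.}$$
*If $\omega_0\in W^{2,2}$ and $\omega_0\neq0$, then*
$$\liminf_{t\to\infty}\tfrac1t\log\|\nabla\omega_t\|_{L^1}\ge\lambda\quad\text{a.s.} \tag{2}$$

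**(c) Exponential damping.** *There is $M_0>0$, depending only on the noise, such that $\|u_t\|_\infty$ decays exponentially a.s. if $M\le M_0$. For the noise $(\kappa\xi_j)$ one may take the threshold $\kappa^2M_0$.*

**(d) Stability.** *There is an integer $m$ with the following property. Given $0\ne\omega_0\in W^{2,2}$ and $\eta>0$, there is $\delta>0$ such that (2) holds with $\lambda-\eta$ for every noise $(\tilde\xi_j)$, admissible or not, satisfying $\sum_j\|\tilde\xi_j-\xi_j\|_{C^m}^2\le\delta^2$.*

By (a), $\omega_t\rightharpoonup0$ while $\|\omega_t\|_2$ is constant. So a nonzero orbit almost surely has no strong $L^2$ limit point as $t\to\infty$, and $\delta_0$ is the only invariant probability measure on bounded vorticities. By (b) and interpolation, the norms that [LC] prove finite satisfy
$$\liminf_{t\to\infty} \tfrac1t\log\|\omega_t\|_{W^{k,2}}\ge k\lambda\quad\text{a.s.}$$
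Part (d) covers anisotropic and inhomogeneous perturbations, and all sufficiently long finite truncations of an admissible noise.

**Theorem 2.** *The following noises are admissible.*

**(i) Every isotropic noise on $\mathbb S^2$ other than rigid rotations.** *Take the fields $\sigma_l\nabla^\perp Y_{lm}$, where $Y_{lm}$ are real orthonormal spherical harmonics, $\sigma_l$ decays rapidly, and $\sigma_l\neq0$ for some $l\ge2$. Then*
$$\lambda=\tfrac18\sum_l\sigma_l^2(2l+1)(l-1)l(l+1)(l+2).$$

**(ii) Isotropic noise of short range on $\mathbb T^2$.** *Let $\Theta\in C_c^\infty(\{|z|<1\})$ be radial, and suppose that for some $b$*
$$0<\hat\Theta(k+k')\le b\,e^{b|k'|^{1/2}}\hat\Theta(k)\qquad(k,k'\in\mathbb R^2). \tag{3}$$
*Such functions exist. For $r\le r_0(\Theta)$, take the homogeneous noise whose stream function has covariance $\Theta((x-y)/r)$.*

### Previous results

**Long-time behaviour of (1).** Flandoli, Galeati and Luo [FGL1, FGL2] showed that, in a high-frequency scaling limit of the noise, solutions approach Navier–Stokes solutions on finite time intervals. They note in [FGL1] that in general it is unclear whether the noise increases or decreases the energy.

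Luo, Tang and Zhao [LTZ] proved exponential mixing for a regularized Biot–Savart law, with rough noise of large intensity. Luo and Tang [LT] proved exponential decay for Euler with rough noise and small data. Energy decay on the sphere was observed numerically in [EJP]. For passive scalars, exponential mixing is known [DKK, GY, LTZ].

**Deterministic Euler.** Šverák conjectured that generic orbits are not precompact in $L^2$. Yudovich conjectured that vorticity gradients grow without bound for a substantial set of data. See [DE] for both conjectures.

Alazard and Said [AS] proved unboundedness, without a rate, for Baire-generic data. Exponential or faster growth is known for specially constructed solutions [KS, Z, CZ]. It is also known for fluids stirred by solid rods in a pseudo-Anosov pattern [B].

To my knowledge, no convergence as $t\to\infty$ and no growth rate were known for (1) with a fixed smooth noise. Parts (a) and (b) need no smallness of the data, largeness or roughness of the noise, or regularization. I do not prove that the decay in (a) is exponential for large data, and I make no claim about the deterministic equation.

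### Method

Since $\|\nabla u_t\|_2$ stays comparable to $\|\omega_0\|_2$, the fluid's own strain never becomes small relative to a weak noise. The problem is therefore not a perturbation of the passive one.

For (a), we show that rare favourable stretches of noise reduce the energy, and that (A1) keeps it low afterwards. Using the sign of the Itô term in the energy balance follows Coghi and Maurelli [CM].

For (b), we use only that $u$ is small in $C^0$. We pull a material curve taut around randomly chosen fluid particles. The noise stretches the taut string at almost the full rate, and a $C^0$-small drift barely shortens it. Boyland [B] suggested that aperiodic tangles of fluid trajectories could force such growth. Averaging over configurations of particles is an idea of Gambaudo and Ghys [GG].

## 2. Preliminaries

**Flows.** Let $\phi_{s,t}$ be the flow of $d\phi=\sum_j\xi_j(\phi)\circ dW^j$. It consists of smooth area-preserving diffeomorphisms and is independent of $\mathcal F_s$.

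For a diffeomorphism $\phi$, let $\|\phi\|$ be the maximum of $2$ and the sup norms of the first and second derivatives of $\phi^{\pm1}$. The variables
$$K_k=\sup_{k\le t\le k+1}\|\phi_{k,t}\|$$
are i.i.d., and $\mathbb EK_0^4$ is bounded in terms of $\sum_j\|\xi_j\|_{C^m}^2$ for a fixed $m$ [K, Ch. 4].

**Solutions.** A solution is an adapted continuous family of area-preserving homeomorphisms satisfying
$$dX_t=u_t(X_t)\,dt+\sum_j\xi_j(X_t)\circ dW^j,\qquad X_0=\mathrm{id}, \tag{4}$$
with $u_t=\nabla^\perp G(\omega_0\circ X_t^{-1})$. By the Itô–Wentzell formula, $Y_t=\phi_{s,t}^{-1}\circ X_t$ solves
$$\dot Y_t=D\phi_{s,t}(Y_t)^{-1}u_t(X_t). \tag{5}$$
For $s=0$ this is, path by path, the Lagrangian Euler equation for the metric pulled back by $\phi_{0,t}$. Its Biot–Savart kernel obeys the usual bounds, so the classical iteration [MP, Ch. 2] gives a global adapted solution on either surface. Our proofs apply to any such solution.

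Put $\mathcal E_t=\|u_t\|_2^2=\langle G\omega_t,\omega_t\rangle$. The Gagliardo–Nirenberg inequality gives
$$\|u_t\|_\infty\le C\|u_t\|_2^{1/3}\|u_t\|_{W^{1,4}}^{2/3}\le CM^{2/3}\mathcal E_t^{1/6}. \tag{6}$$

**Quadratic forms.** We use the standard pseudodifferential calculus. If $B$ has principal symbol $b$, then $[L_j,B]$ has the same order and principal symbol $H_jb$, where $H_j$ is the lift of $\xi_j$ to $T^*S$. Conjugation by a diffeomorphism preserves the order. All the bounds we use involve finitely many derivatives of the $\xi_j$.

Set
$$A=G^{1/2},\qquad Q(f)=\langle Af,f\rangle=\|f\|_{H^{-1/2}}^2.$$
Every operator $B$ of order $-1$ satisfies $|\langle Bf,f\rangle|\le CQ(f)$ for mean-zero $f$.

Let $B_t$ be a $C^1$ family of symmetric operators of order at most $-1$, and let $f_t=f\circ X_t^{-1}$ with $f\in L^2$. Then
$$d\langle Bf_t,f_t\rangle=\Big(\langle(\dot B+\mathcal LB)f_t,f_t\rangle+2\langle f_t,u_t\cdot\nabla Bf_t\rangle\Big)dt+\sum_j\langle[L_j,B]f_t,f_t\rangle\,dW^j. \tag{7}$$
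For smoothing $B$ of finite rank, this follows from (4) and the product rule. In general, apply it to $\chi(\varepsilon\Delta)B\chi(\varepsilon\Delta)$, where $\chi\in C_c^\infty$ equals $1$ near $0$. These operators are bounded in order $-1$, so dominated convergence gives (7). The stochastic integral is a true martingale, because $\|f_t\|_2$ is constant.

Since $u\cdot\nabla G\omega=0$, (A1) and (7) show that **$\mathcal E_t$ is a bounded supermartingale**.

## 3. Two estimates

For $\mu>0$ let $R_\mu=(\mu-\Delta)^{-1}$ on mean-zero functions. Then
$$A=\frac1\pi\int_0^\infty R_\mu\,\mu^{-1/2}\,d\mu. \tag{8}$$

**Lemma 3.** *For admissible noise:*

1. *$\mathbb E\log|D\phi_{0,1}v|\ge\lambda$ for every unit tangent vector $v$.*
2. *$\mathcal LA\le-cA$ for some $c>0$.*

*Proof.* For nonzero covectors $\zeta$, put
$$\mathfrak d=\tfrac12\sum_jH_j^2\log|\zeta|,\qquad \beta=\sum_j(H_j\log|\zeta|)^2.$$
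We have $H_j\log|\zeta|=-\langle\nabla_e\xi_j,e\rangle$ with $e=\zeta/|\zeta|$, so $\beta\ge\lambda$. Also
$$\tfrac12\sum_jH_j^2|\zeta|^{-p}=\Big(-p\,\mathfrak d+\tfrac{p^2}2\beta\Big)|\zeta|^{-p}. \tag{9}$$
For $p=2$ this is the principal symbol of $\mathcal LG$, which is nonpositive by (A1). Hence $\mathfrak d\ge\beta\ge\lambda$.

The covector $\zeta_t=(D\phi_{0,t})^{-T}v^\perp$ solves $d\zeta=\sum_jH_j\circ dW^j$. Thus $\log|\zeta_t|$ has drift $\mathfrak d\ge\lambda$. Area preservation gives $|\zeta_t|=|D\phi_{0,t}v|$, which proves part 1.

For part 2, let $J_\mu=(1+\mu G)^{-1}$ and $G_j=[L_j,G]$. The operator $G_j$ is bounded and symmetric. We have
$$R_\mu=(1-J_\mu)/\mu,\qquad [L_j,J_\mu]=-\mu J_\mu G_jJ_\mu.$$
Commuting once more gives
$$\mathcal LR_\mu=J_\mu(\mathcal LG)J_\mu-\mu\sum_jJ_\mu G_jJ_\mu G_jJ_\mu\le0. \tag{10}$$
Testing on smooth functions and using (8), we get $\mathcal LA\le0$.

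By (9) with $p=1$, the nonnegative operator $-A^{-1/2}(\mathcal LA)A^{-1/2}$ has order zero and principal symbol at least $\lambda/2$. Its essential spectrum therefore lies in $[\lambda/2,\infty)$. If part 2 fails, there is a nonzero mean-zero $f$ with $(\mathcal LA)f=0$, and $f$ is smooth by ellipticity.

By (8) and (10), $G_jJ_\mu f=0$ for all $j$ and all $\mu>0$. The function $\mu\mapsto G_jJ_\mu f$ is meromorphic, so it vanishes identically. Taking residues gives $G_jf_\nu=0$ for each eigencomponent $f_\nu$ of $f$. This says that every $L_jf_\nu$ lies in the eigenspace of $f_\nu$, contradicting (A3). ∎

The next estimate has no logarithmic loss, although $\nabla u$ need not be bounded.

**Lemma 4.** *Let $\Phi$ be a smooth area-preserving diffeomorphism. Put $Uf=f\circ\Phi^{-1}$ and $A_\Phi=U^*AU$. If $\omega$ has mean zero, $\|\omega\|_\infty\le M$ and $u=\nabla^\perp G\omega$, then*
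$$|\langle\omega,u\cdot\nabla A_\Phi\omega\rangle|\le C(\|\Phi\|)\,M\,Q(\omega).$$

*Proof.* Primes refer to the metric $g'$ pulled back by $\Phi$, which has the same area form. Put
$$\chi=R_\mu\omega,\qquad \psi=U^*R_\mu U\omega=(\mu-\Delta')^{-1}\omega,$$
and let $V=\langle\chi,\omega\rangle=\mu\|\chi\|_2^2+\|\nabla\chi\|_2^2$. We have
$$V=\sup_f\big(2\langle\omega,f\rangle-\mu\|f\|_2^2-\|\nabla f\|_2^2\big).$$
Comparing with the same formula for $g'$ gives $\langle\psi,\omega\rangle\le CV$. Hence $\|\nabla\psi\|_2^2\le CV$.

The maximum principle gives $\|\psi\|_\infty\le M/\mu$, so $\|\Delta'\psi\|_\infty\le2M$. Apply the elliptic interpolation inequality $\|\nabla f\|_\infty^2\le C\|f\|_\infty\|\Delta f\|_\infty$ to $f=U\psi$. It yields
$$\|\nabla\psi\|_\infty\le CM\mu^{-1/2}.$$

Since $G\omega=\mu G\chi+\chi$, we can write $u=v+w$ with
$$v=\mu\nabla^\perp G\chi,\quad \|v\|_{H^1}\le C\sqrt{\mu V},\qquad w=\nabla^\perp\chi,\quad \|w\|_2\le\sqrt V.$$
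Directly, $|\langle\omega,w\cdot\nabla\psi\rangle|\le CMV$. For $v$, substitute $\omega=\mu\psi-\Delta'\psi$ and integrate by parts, using $\operatorname{div}v=0$:
$$|\langle\omega,v\cdot\nabla\psi\rangle|=\Big|\int g'(\nabla'_{\nabla'\psi}v,\nabla'\psi)\Big|\le C\|v\|_{H^1}\|\nabla\psi\|_2\|\nabla\psi\|_\infty\le CMV.$$
Add the two bounds and integrate in $\mu$ as in (8). ∎

## 4. Decay of the velocity

**Proof of Theorem 1(c).** By (7) and Lemmas 3 and 4, the drift of $Q(\omega_t)$ is at most $(-c+C_0M)Q(\omega_t)$, where $C_0$ depends only on $S$. Put $M_0=c/(2C_0)$.

If $M\le M_0$, then $e^{ct/2}Q(\omega_t)$ is a nonnegative supermartingale, so it is a.s. bounded. Now use $\mathcal E_t\le CQ(\omega_t)$ and (6). Multiplying the noise by $\kappa$ multiplies $c$ by $\kappa^2$. ∎

For large $M$ we use rare events.

**Lemma 5.** *There are $a,b,h,C_1>0$, depending only on the noise and $M$, such that for all $s\ge0$ and integers $n\ge1$,*
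$$\mathbb P\big(\mathcal E_{s+nh}\le C_1e^{-an}\mid\mathcal F_s\big)\ge\tfrac14e^{-bn}.$$

*Proof.* Put $A_j(\tau)=e^{\tau L_j}Ae^{-\tau L_j}$. This is a smooth family of operators of order $-1$, and $A_j'=[L_j,A_j]$. By Lemma 3, there is a finite $N$ with
$$\tfrac12\sum_{j\le N}A_j''(0)\le-\tfrac c2A.$$
Taylor's formula then gives $\tau>0$ and $\theta\in(0,\frac12)$ such that
$$\frac1{2N}\sum_{j\le N}\big(A_j(\tau)+A_j(-\tau)\big)\le(1-2\theta)A.$$
We can therefore choose $j\le N$ and $\sigma=\pm1$, $\mathcal F_s$-measurably, with
$$\langle A_j(\sigma\tau)\omega_s,\omega_s\rangle\le(1-2\theta)Q(\omega_s).$$

Use Girsanov's theorem to pass to a measure $\tilde{\mathbb P}$ under which $W^j$ has drift $\sigma\tau/h$ on $[s,s+h]$. Apply (7) with
$$B_t=A_j\big(\sigma\tau(1-(t-s)/h)\big),\qquad q_t=\langle B_t\omega_t,\omega_t\rangle.$$
The new drift cancels the term $\dot B_t=-(\sigma\tau/h)[L_j,B_t]$ exactly. By Lemma 4 and $q_t\asymp Q(\omega_t)$, the remaining drift is at most $C(1+M)q_t$, with $C$ independent of $h$. For $h$ small,
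$$\tilde{\mathbb E}[Q(\omega_{s+h})\mid\mathcal F_s]\le e^{C(1+M)h}(1-2\theta)Q(\omega_s)\le(1-\theta)Q(\omega_s).$$

Repeat this on $n$ consecutive intervals, and put $e^{-a}=1-\theta$. By Markov's inequality, for a suitable $C_1$ the event $\mathcal G=\{\mathcal E_{s+nh}\le C_1e^{-an}\}$ satisfies $\tilde{\mathbb P}(\mathcal G\mid\mathcal F_s)\ge\frac12$.

The added drift has constant length $\tau/h$. So the density $Z=d\tilde{\mathbb P}/d\mathbb P$ satisfies $\mathbb E[Z^2\mid\mathcal F_s]=e^{n\tau^2/h}$. The Cauchy–Schwarz inequality gives
$$\tfrac14\le e^{n\tau^2/h}\,\mathbb P(\mathcal G\mid\mathcal F_s).$$
Take $b=\tau^2/h$. ∎

**Proof of Theorem 1(a).** Stop at the first of the times $s+nh,\ s+2nh,\dots$ at which $\mathcal E\le C_1e^{-an}$. Lemma 5 and optional stopping for the supermartingale $\mathcal E$ give
$$\mathbb E[\mathcal E_{s+t}\mid\mathcal F_s]\le C_1e^{-an}+CM^2\exp\Big(-\tfrac14e^{-bn}\Big\lfloor\frac t{nh}\Big\rfloor\Big).$$
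For $t\ge2$, take $n=\lceil(\log t)/(2b)\rceil$. Since $\mathcal E$ is bounded, we obtain, with $\alpha_0=a/(2b)$,
$$\mathbb E[\mathcal E_{s+t}\mid\mathcal F_s]\le Ct^{-\alpha_0}\qquad(t>0). \tag{11}$$

The maximal inequality for nonnegative supermartingales now gives
$$\mathbb P\Big(\sup_{t\ge2^k}\mathcal E_t>2^{-k\alpha_0/2}\Big)\le C2^{-k\alpha_0/2}.$$
By Borel–Cantelli, $\mathcal E_t=O(t^{-\alpha_0/2})$ a.s. Together with (6) and (11), this proves both velocity bounds with $\alpha=\alpha_0/12$.

Finally, let $f_t=f\circ X_t^{-1}$. From (7), Lemma 3 and $\|\nabla Af_t\|_2=\|f\|_2$,
$$\frac d{dt}\mathbb EQ(f_t)\le-c\,\mathbb EQ(f_t)+2\|f\|_2^2\,\mathbb E\|u_t\|_\infty.$$
Gronwall's lemma gives the last assertion. ∎

## 5. Taut strings

This section is deterministic. Let $P\subset S$ be finite and let $\Gamma$ be a loop in $S\setminus P$. Define $\ell(\Gamma,P)$ as the infimum of the lengths of loops freely homotopic to $\Gamma$ in $S\setminus P$. For a diffeomorphism $\phi$,
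$$\ell(\phi\Gamma,\phi P)\ge\ell(\Gamma,P)/\operatorname{Lip}(\phi^{-1}). \tag{12}$$

Call $(\Gamma,P)$ **$\rho$-good** if $\ell(\Gamma,P)\ge\rho$ and every point of $S$ lies within distance $\rho^2$ of $P$. The next lemma says that a diffeomorphism takes a taut string to an almost taut string, however complicated the string is.

**Lemma 6.** *For each $K$ there are $\rho_K,C_K>0$ with the following property. If $\rho\le\rho_K$ and $(\Gamma,P)$ is $\rho$-good, there is a closed geodesic polygon $\gamma$ of length $\ell(\Gamma,P)$, depending only on $(\Gamma,P)$, such that*
$$\ell(\phi\Gamma,\phi P)\ge(1-C_K\rho)\operatorname{length}(\phi\gamma)\qquad\text{whenever }\|\phi\|\le K.$$

*Proof.*

**Step 1: reduction to finitely many variables.** The Delaunay cells of $P$ are convex polygons inscribed in discs with no point of $P$ in their interiors. These discs have radius at most $\rho^2$. Cutting the cells by diagonals gives a geodesic triangulation with vertex set $P$ and triangles of diameter at most $2\rho^2$.

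The surface $S\setminus P$ deformation retracts onto the dual graph. The class of $\Gamma$ is nontrivial, so it is represented by a closed non-backtracking path in that graph. Let this path cross the closed edges $e_1,\dots,e_N$, indexed cyclically. Then $e_i$ and $e_{i+1}$ are distinct sides of a triangle $T_i$, and $T_{i-1},T_i$ lie on opposite sides of $e_i$.

Any loop in the class that is transverse to the edges has a crossing sequence that reduces to $(e_i)$ by cancellations. It therefore visits points $y_i\in e_i$ in cyclic order. Conversely, any polygon with vertices $y_i$ interior to $e_i$ belongs to the class. Hence
$$\ell(\Gamma,P)=\min_{y_i\in e_i}\sum_id(y_i,y_{i+1}),\qquad \ell(\phi\Gamma,\phi P)\ge\min_{y_i\in e_i}\sum_id(\phi y_i,\phi y_{i+1}). \tag{13}$$
Let $\gamma=(x_i)$ attain the first minimum.

**Step 2: localization.** Cut $\gamma$ at vertices into blocks of length between $\rho$ and $3\rho$. Fix a block $x_p,\dots,x_q$. Its triangles lie within distance $4\rho$ of $x_p$.

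Use a chart centred at $x_p$ in which geodesics are straight: an isometric chart on the torus, and central projection on the sphere. Put $B_0=D\phi(x_p)$. In this region,
$$d(y,y')=(1+O(\rho))|y-y'|.$$
Both $d(\phi y,\phi y')$ and the length of $\phi([y,y'])$ equal $(1+O_K(\rho))|B_0(y-y')|$.

For a chain $y_i\in e_i$, $p\le i\le q$, and a matrix $B$, define
$$\mathsf L_B(y)=\sum_{p\le i<q}|B(y_{i+1}-y_i)|.$$

**Step 3: a common minimizer.** Among chains with endpoints $x_p,x_q$, one chain $z$ minimizes $\mathsf L_B$ for every invertible $B$. This fact is known in computational geometry [HS]. Here is a proof.

Glue disjoint copies of $T_p,\dots,T_{q-1}$ along $e_{p+1},\dots,e_{q-1}$, and equip each with the norm $|B\cdot|$. Gluing CAT(0) spaces along closed convex subsets gives a CAT(0) space [BH, II.11.1]. The minimum of $\mathsf L_B$ is the distance from $x_p$ to $x_q$ in this space.

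In a CAT(0) space, local geodesics are minimizing [BH, II.1.4]. A polygonal path is a local geodesic exactly when its angle at every corner, measured inside the space, is at least $\pi$. An invertible linear map acts on directions by a homeomorphism commuting with the half-turn, so it preserves this condition. The geodesic for $B=I$ is therefore a geodesic for every $B$.

**Step 4: comparison.** Let $B$ tend to a matrix of rank one in Step 3. For every $\theta\in\mathbb R^2$ we get
$$D(\theta):=\sum_i|\theta\cdot(x_{i+1}-x_i)|-\sum_i|\theta\cdot(z_{i+1}-z_i)|\ge0.$$
Cauchy's formula $|v|=\frac14\int_{|\theta|=1}|\theta\cdot v|\,d\theta$ and a change of variables on the circle give
$$\mathsf L_{B_0}(x)-\mathsf L_{B_0}(z)=\tfrac14\int D(B_0^T\theta)\,d\theta\le \tfrac{C_K}4\int D(\theta)\,d\theta=C_K\big(\mathsf L_I(x)-\mathsf L_I(z)\big).$$
Minimality of $\gamma$ gives $\mathsf L_I(x)\le(1+O(\rho))\mathsf L_I(z)$. So the right side is $O_K(\rho^2)$.

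Now let $y$ be any chain. Moving its endpoints to $x_p,x_q$ changes $\mathsf L_{B_0}(y)$ by $O_K(\rho^2)$. Since $\mathsf L_{B_0}(x)\ge\rho/(2K)$,
$$\mathsf L_{B_0}(y)\ge\mathsf L_{B_0}(z)-O_K(\rho^2)\ge(1-O_K(\rho))\,\mathsf L_{B_0}(x).$$
Convert back using Step 2, sum over the blocks, and apply (13). ∎

Let $\operatorname{sep}P$ be the least distance between two points of $P$.

**Lemma 7.** *Let $\Psi_t$, $t_0\le t\le t_1$, be a continuous family of homeomorphisms. Suppose the points of $P$ have $C^1$ trajectories with speed at most $v(t)$. Then*
$$\ell(\Psi_{t_1}\Gamma,\Psi_{t_1}P)\ge\ell(\Psi_{t_0}\Gamma,\Psi_{t_0}P)\,\exp\Big(-C\int_{t_0}^{t_1}\frac{v(t)}{\operatorname{sep}(\Psi_tP)}\,dt\Big).$$

*Proof.* Use cutoffs in disjoint discs to extend the velocities of the points $\Psi_tP$ to a spatially smooth vector field with Lipschitz constant at most $Cv(t)/\operatorname{sep}(\Psi_tP)$. Let $h_t$ be its flow from time $t_0$. Then $h_t\Psi_{t_0}=\Psi_t$ on $P$.

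The loops $h_t^{-1}\Psi_t\Gamma$ form a homotopy in $S\setminus\Psi_{t_0}P$. Hence $\Psi_{t_1}\Gamma$ is homotopic to $h_{t_1}\Psi_{t_0}\Gamma$ in $S\setminus\Psi_{t_1}P$. Apply (12) to $h_{t_1}$, bounding the Lipschitz constant of its inverse by Gronwall's lemma. ∎

## 6. Exponential stretching

The following proposition does not use the Biot–Savart law or any derivative of the drift.

**Proposition 8.** *Suppose a noise satisfies $\mathbb E\log|D\phi_{0,1}v|\ge\lambda'$ for all unit vectors $v$. Let $\Gamma$ be a Jordan curve of zero area, and let $\eta>0$. There are an open set $U\supset\Gamma$ and a constant $C_\eta$, depending only on $\Gamma$, $\eta$ and a bound for $\mathbb EK_0^4$, with the following property.*

*Let $X_t$ be adapted area-preserving homeomorphisms solving (4) for some bounded, continuous, adapted drift $u$. Let $\Lambda_t$ be the infimum of the lengths of loops homotopic to $X_t\Gamma$ within $X_tU$. Then a.s.*
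$$\liminf_{t\to\infty}\frac{\log\Lambda_t}t\ge\lambda'-7\eta-C_\eta\bar u,\qquad \bar u:=\limsup_{t\to\infty}\Big(\frac1t\int_0^t\|u_s\|_\infty^2\,ds\Big)^{1/2}.$$

*Proof.*

**Step 1: parameters.** Choose $K$ with $\mathbb E[1_{K_0>K}\log K_0]\le\eta$. Let $a_0>0$ be the least area of a component of $S\setminus\Gamma$. Choose $\rho\le\min(\rho_K,\frac14)$ so small that $1-C_K\rho\ge e^{-\eta}$ and discs of radius $\rho$ have area at most $a_0/2$.

**Step 2: random marked points.** Let $P$ consist of $n$ independent uniform points. For an area-preserving homeomorphism $X$, the set $XP$ has the same law. We claim that
$$\operatorname{Prob}\big((X\Gamma,XP)\text{ is not }\rho\text{-good}\big)\le\varepsilon_n, \tag{14}$$
where $\varepsilon_n\to0$ independently of $X$.

The density condition holds with probability tending to one. Suppose that $\ell(X\Gamma,XP)<\rho$. Then $X\Gamma$ is homotopic in $S\setminus XP$ to a loop inside a disc $D$ of diameter less than $\rho$. In particular, $X\Gamma$ is contractible in $S$ and has two sides.

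Two marked points outside $D$ can be joined by an arc avoiding $D$. By homotopy invariance of the mod 2 intersection number with this arc, they lie on the same side of $X\Gamma$. So one side contains no two marked points at distance at least $\rho$.

A given pair lies in a given side, at distance at least $\rho$, with probability at least $a_0^2/2$. Using disjoint pairs, the probability that $\ell(X\Gamma,XP)<\rho$ is at most $2(1-a_0^2/2)^{\lfloor n/2\rfloor}$. This proves (14).

Fix $n$ with $\varepsilon_n\le\frac14$ and $\varepsilon_n\mathbb E\log K_0\le\eta$. Choose an open $U\supset\Gamma$ of area at most $1/(4n)$. Let $\nu$ be the law of $P$ conditioned on $P\cap U=\emptyset$ and on $(\Gamma,P)$ being $\rho$-good. This event has probability at least $\frac12$, so $\nu$ is at most twice the uniform law. Define
$$F_t=\int\log\ell(X_t\Gamma,X_tP)\,\nu(dP).$$
Then $F_0\ge\log\rho$ and $F_t\le\log\Lambda_t$.

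**Step 3: one unit of noise.** Fix $k$ and write $\phi=\phi_{k,k+1}$. If $(X_k\Gamma,X_kP)$ is $\rho$-good, let $\gamma$ be its polygon from Lemma 6, parametrized by arclength. Break ties by a fixed lexicographic rule, so that $\gamma$ is a measurable function of $(X_k,P)$. Put
$$Z_k(P)=\frac1{\operatorname{length}\gamma}\int_\gamma\log|D\phi\,\dot\gamma|.$$
For other $P$, put $Z_k(P)=\log|D\phi\,v_0|$ with a fixed unit vector $v_0$.

In both cases $|Z_k(P)|\le\log K_k$. Since $\phi$ is independent of $\mathcal F_k$, the average $\bar Z_k=\int Z_k\,d\nu$ satisfies
$$\mathbb E[\bar Z_k\mid\mathcal F_k]\ge\lambda'. \tag{15}$$

If the pair is $\rho$-good and $K_k\le K$, Lemma 6 and Jensen's inequality give
$$\log\frac{\ell(\phi X_k\Gamma,\phi X_kP)}{\ell(X_k\Gamma,X_kP)}\ge Z_k(P)-\eta.$$
In every case, (12) bounds the left side below by $-\log K_k\ge Z_k(P)-2\log K_k$. By (14), the pairs that are not $\rho$-good have $\nu$-measure at most $2\varepsilon_n$.

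**Step 4: the drift.** The area-preserving homeomorphisms
$$\Psi_t=\phi\circ\phi_{k,t}^{-1}\circ X_t,\qquad k\le t\le k+1,$$
join $\phi X_k$ to $X_{k+1}$. By (5), their trajectories have speed at most $K_k^2\|u_t\|_\infty$. Since $1/d(x,y)$ is integrable on $S\times S$,
$$\int\frac{\nu(dP)}{\operatorname{sep}(\Psi_tP)}\le Cn^2.$$
Lemma 7 and Step 3 now give
$$F_{k+1}-F_k\ge\bar Z_k-\eta-2\big(1_{K_k>K}+2\varepsilon_n\big)\log K_k-Cn^2K_k^2\int_k^{k+1}\|u_t\|_\infty\,dt.$$

Sum over $k$. Apply the martingale strong law and (15) to $\bar Z_k$, and the ordinary strong law to the functions of $K_k$. Use Cauchy–Schwarz on the last term. We obtain
$$\liminf_{k\to\infty}\frac{F_k}k\ge\lambda'-7\eta-Cn^2(\mathbb EK_0^4)^{1/2}\,\bar u.$$
For $k\le t\le k+1$, (12) and the same isotopy argument give
$$F_t\ge F_k-\log K_k-Cn^2K_k^2\sup_s\|u_s\|_\infty=F_k-o(k)\quad\text{a.s.}$$
This proves the proposition. ∎

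**Proof of Theorem 1(b).** Part (a) gives $\bar u=0$, and Lemma 3 allows $\lambda'=\lambda$. Since $\operatorname{length}(X_t\Gamma)\ge\Lambda_t$, the first assertion follows by letting $\eta\to0$ along a sequence.

Now let $0\ne\omega_0\in W^{2,2}$. It is continuous and nonconstant. Almost every level set is a finite disjoint union of $C^1$ Jordan curves. For $C^2$ functions this is Sard's theorem, and for $W^{2,1}$ functions it is the theorem of [BKK], applied in charts.

Choose such a level $c$ strictly between the extrema of $\omega_0$. Since $S$ is connected, $\omega_0-c$ changes sign across one of these curves. Call it $\Gamma$.

Given $\eta$, take $U$ from Proposition 8. There are a closed annulus $\mathcal A\subset U$ with core $\Gamma$ and an $\varepsilon>0$ such that $\omega_0\ge c+2\varepsilon$ on one boundary circle and $\omega_0\le c-2\varepsilon$ on the other. The same inequalities hold for $\omega_t$ on the boundary of $X_t\mathcal A$.

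Let $f$ be smooth with $\|f-\omega_t\|_\infty<\varepsilon$, and let $s\in(c-\varepsilon,c+\varepsilon)$ be a regular value of $f$. The set $\{f=s\}\cap X_t\mathcal A$ is a finite union of disjoint circles separating the two boundary components. One of these circles is homotopic to the core, so its length is at least $\Lambda_t$. The coarea formula gives
$$\|\nabla f\|_1\ge\varepsilon\Lambda_t/C.$$

If $\omega_t\in W^{1,1}$, approximate it by such $f$ uniformly and in $W^{1,1}$. Otherwise we read $\|\nabla\omega_t\|_1$ as $+\infty$. In either case $\|\nabla\omega_t\|_1\ge\varepsilon\Lambda_t/C$ for all $t$. Apply Proposition 8 and let $\eta\to0$. ∎

**Proof of Theorem 1(d).** Take $m$ large enough to control all the constants above, and use tildes for the perturbed noise. For small $\delta$, continuity of the commutators gives
$$\tilde{\mathcal L}G\le C\delta G,\qquad \tilde{\mathcal L}A\le-\tfrac c2A,\qquad \tilde{\mathfrak d}\ge\lambda-C\delta.$$
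The proof of Lemma 5 applies with the same $N$ and with constants uniform in the perturbation. The process $e^{-C\delta t}\mathcal E_t$ is now a supermartingale, so (11) holds with an extra factor $e^{C\delta t}$. With $T=1/\delta$,
$$\mathbb E[\mathcal E_{s+T}\mid\mathcal F_s]\le C\delta^{\alpha_0}\qquad\text{for all }s\ge0.$$

The bounded variables $I_k=T^{-1}\int_{kT}^{(k+1)T}\mathcal E_t\,dt$ therefore satisfy $\mathbb E[I_k\mid\mathcal F_{(k-1)T}]\le C\delta^{\alpha_0}$. Apply the martingale strong law separately to even and odd $k$. Together with (6) and Jensen's inequality, this gives $\bar u\le C\delta^{\alpha_0/6}$ a.s.

Use Proposition 8 with $\lambda'=\lambda-C\delta$ and with $\eta/14$ in place of $\eta$. Its constant does not depend on $\delta$. For small $\delta$ the resulting rate is at least $\lambda-\eta$, and the coarea argument above finishes the proof. ∎

## 7. Proof of Theorem 2

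Let $D_j=\xi_j(x)\cdot\nabla_x+\xi_j(y)\cdot\nabla_y$. The kernel of $\mathcal LG$ is obtained by applying $\frac12\sum_jD_j^2$ to the kernel of $G$. Since $\mathcal LG$ has order $-2$, its kernel is square integrable. It suffices to compute it off the diagonal.

### The sphere

Put $s=x\cdot y$ and $\Theta(s)=\sum_l\sigma_l^2(2l+1)P_l(s)$, where $P_l$ are the Legendre polynomials. Write $\xi_j(x)=x\times\nabla h_j(x)$. The addition theorem gives $\sum_jh_j(x)h_j(y)=\Theta(s)$. We have
$$D_js=(x\times y)\cdot\big(\nabla h_j(y)-\nabla h_j(x)\big).$$
Differentiating the covariance in the direction $x\times y$, which is tangent at both points, gives
$$a(s):=\tfrac12\sum_j(D_js)^2=(1-s^2)\big(\Theta'(1)-\Theta'(s)\big).$$

The operator $\frac12\sum_jD_j^2$ is symmetric and rotation invariant, and $s$ is uniformly distributed on $[-1,1]$. It therefore acts on functions of $s$ as $F\mapsto(aF')'$. The kernel of $G$ is $-\log(1-s)$ plus a constant. So the kernel of $\mathcal LG$ is
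$$\Big(\frac{a(s)}{1-s}\Big)'=\Theta'(1)-\big((1+s)\Theta'(s)\big)'.$$

Differentiation and multiplication by $s$ preserve nonnegativity of Legendre coefficients, because
$$P_l'=\sum_{k=l-1,\,l-3,\dots}(2k+1)P_k,\qquad (2l+1)sP_l=(l+1)P_{l+1}+lP_{l-1}.$$
Thus $((1+s)\Theta')'$ is a positive semidefinite kernel. Constants vanish on mean-zero functions, so (A1) holds.

Letting $y\to x$ in the direction $e$,
$$\sum_j\langle\nabla_e\xi_j,e\rangle^2=\lim_{s\to1}\frac{2a(s)}{4(1-s)^2}=\Theta''(1).$$
Since $P_l''(1)=(l-1)l(l+1)(l+2)/8$, this gives (A2) and the formula for $\lambda$.

For (A3), fix $l\ge2$ with $\sigma_l\neq0$. Let $\mathcal H_n$, $n\ge1$, be the complex space of spherical harmonics of degree $n$. The subspace
$$\{f\in\mathcal H_n:\ \nabla^\perp Y\cdot\nabla f\in\mathcal H_n\text{ for all }Y\in\mathcal H_l\}$$
is rotation invariant, so it is either zero or all of $\mathcal H_n$. With $w=x_1+ix_2$, take $Y=w^l$ and $f=x_3w^{n-1}$. Then
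$$\nabla^\perp Y\cdot\nabla f=\pm il\,w^{l+n-1}\notin\mathcal H_n.$$
The subspace is therefore zero, which proves (A3).

### The torus

Functions satisfying (3) exist. Let $\hat\Theta_0(k)=e^{-|k|^{1/2}}$, and let $\chi_0$ be a nonzero real radial bump supported in $|z|<\frac12$. Put $\Theta=\Theta_0\cdot(\chi_0*\chi_0)$. Then $\hat\Theta$ is a positive multiple of $\hat\Theta_0*\hat\chi_0^2$, and it inherits (3) from $\hat\Theta_0$.

Let $r\le\frac14$ and $\Theta_r(z)=\Theta(z/r)$. The fields are $\xi_j=\nabla^\perp h_j$, where the $h_j$ are
$$\big(2r^2\hat\Theta(rk)\big)^{1/2}\cos(k\cdot x),\qquad \big(2r^2\hat\Theta(rk)\big)^{1/2}\sin(k\cdot x),$$
with one $k$ from each pair $\pm k$ in $2\pi\mathbb Z^2\setminus\{0\}$.

Each field satisfies $\xi_j\cdot\nabla\xi_j=0$. On functions of $z=x-y$ we therefore have
$$\tfrac12\sum_jD_j^2=(q(0)-q(z)):\nabla^2,\qquad q=-\nabla^\perp\otimes\nabla^\perp\Theta_r.$$

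The Green function is $g(z)=-\frac1{2\pi}\log|z|+g_0(z)$, where $g_0$ is real analytic for $|z|<1$. The matrix $q(0)$ is scalar, and $\Delta g=1$ away from the origin. Up to a constant, the kernel of $\mathcal LG$ is thus
$$\mathcal K_r=(\nabla^\perp\otimes\nabla^\perp\Theta_r):\nabla^2g,$$
which is supported in $|z|\le r$. Write $\Theta(z)=F(|z|^2)$. Then $\nabla^\perp\otimes\nabla^\perp\Theta=2F'I+4F''z^\perp\otimes z^\perp$, and so
$$r^4\mathcal K_r(rz)=-\tfrac2\pi F''(|z|^2)+r^2(\nabla^\perp\otimes\nabla^\perp\Theta)(z):(\nabla^2g_0)(rz). \tag{16}$$

Write $\hat\Theta(k)=p(|k|^2)$. Fourier transforming $\nabla\Theta=2zF'$ shows that $F'(|z|^2)$ has transform $p_1(|k|^2)$ with $p_1'=p/4$. Repeating this, $F''(|z|^2)$ has transform
$$\frac1{16}\int_{|k|^2}^\infty(s-|k|^2)\,p(s)\,ds\ \ge\ c\,(1+|k|)^2\hat\Theta(k).$$
For the lower bound, restrict to $|k|+1\le\sqrt s\le|k|+2$ and use (3).

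For the last term of (16), insert a cutoff $\chi$ of Gevrey class $3/2$, equal to $1$ on $|z|\le1$ and supported in $|z|<2$. By analyticity of $g_0$, the transform of $\chi(z)(\nabla^2g_0)(rz)$ is $O(e^{-c|k|^{2/3}})$, uniformly in $r\le\frac14$. By (3), the transform of that term is bounded by
$$Cr^2\int|k-k'|^2\,\hat\Theta(k-k')\,e^{-c|k'|^{2/3}}\,dk'\le Cr^2(1+|k|)^2\hat\Theta(k).$$

For small $r$, every Fourier coefficient of $\mathcal K_r$ is therefore strictly negative. This proves (A1). It also proves (A3): an eigenfunction violating (A3) would satisfy $[L_j,G]f=0$ for all $j$, and hence $\langle(\mathcal LG)f,f\rangle=0$.

Finally, for every unit vector $e$,
$$\sum_j\langle\nabla_e\xi_j,e\rangle^2=\partial_e^2\partial_{e^\perp}^2\Theta_r(0)=4r^{-4}F''(0).$$
This is positive because $F''(|z|^2)$ has positive Fourier transform. So (A2) holds. ∎

## References

- **[AS]** T. Alazard, A. R. Said, *Generic small-scale creation in the two-dimensional Euler equation*, arXiv:2603.13079.
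- **[B]** P. Boyland, *Exponential growth in two-dimensional topological fluid dynamics*, arXiv:1210.2697.
- **[BFM]** Z. Brzeźniak, F. Flandoli, M. Maurelli, *Existence and uniqueness for stochastic 2D Euler flows with bounded vorticity*, Arch. Ration. Mech. Anal. 221 (2016).
- **[BH]** M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- **[BKK]** J. Bourgain, M. Korobkov, J. Kristensen, *On the Morse–Sard property and level sets of Sobolev and BV functions*, Rev. Mat. Iberoam. 29 (2013).
- **[CM]** M. Coghi, M. Maurelli, *Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity*, Nonlinearity 39 (2026).
- **[CZ]** X. Chen, Z. Zhang, *Double exponential growth for the Euler equation on the whole plane*, arXiv:2611.11705.
- **[DE]** T. Drivas, T. Elgindi, *Singularity formation in the incompressible Euler equation in finite and infinite time*, EMS Surv. Math. Sci. 10 (2023).
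- **[DKK]** D. Dolgopyat, V. Kaloshin, L. Koralov, *Sample path properties of the stochastic flows*, Ann. Probab. 32 (2004).
- **[EJP]** S. Ephrati, E. Jansson, A. Papini, *Diffusive behavior of transport noise on $\mathbb S^2$*, arXiv:2508.02707.
- **[FGL1]** F. Flandoli, L. Galeati, D. Luo, *Scaling limit of stochastic 2D Euler equations with transport noises to the deterministic Navier–Stokes equations*, arXiv:1905.12352.
- **[FGL2]** F. Flandoli, L. Galeati, D. Luo, *Quantitative convergence rates for scaling limit of SPDEs with transport noise*, J. Differential Equations 394 (2024).
- **[GG]** J.-M. Gambaudo, É. Ghys, *Commutators and diffeomorphisms of surfaces*, Ergodic Theory Dynam. Systems 24 (2004).
- **[GY]** B. Gess, I. Yaroslavtsev, *Stabilization by transport noise and enhanced dissipation in the Kraichnan model*, arXiv:2104.03949.
- **[HS]** J. Hershberger, J. Snoeyink, *Computing minimum length paths of a given homotopy class*, Comput. Geom. 4 (1994).
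- **[K]** H. Kunita, *Stochastic Flows and Stochastic Differential Equations*, Cambridge, 1990.
- **[KS]** A. Kiselev, V. Šverák, *Small scale creation for solutions of the incompressible two-dimensional Euler equation*, Ann. of Math. 180 (2014).
- **[LC]** O. Lang, D. Crisan, *Well-posedness for a stochastic 2D Euler equation with transport noise*, arXiv:1907.00451.
- **[LT]** D. Luo, B. Tang, *Anomalous regularity and scaling limit by rough transport noise for stochastic 2D fluid models on the torus*, arXiv:2611.12003.
- **[LTZ]** D. Luo, B. Tang, G. Zhao, *An elementary approach to mixing and dissipation enhancement by transport noise*, arXiv:2402.07484.
- **[MP]** C. Marchioro, M. Pulvirenti, *Mathematical Theory of Incompressible Nonviscous Fluids*, Springer, 1994.
- **[Z]** A. Zlatoš, *Exponential growth of the vorticity gradient for the Euler equation on the torus*, Adv. Math. 268 (2015).
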